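\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dx}{\partial_x}
\newcommand{\dt}{\partial_t}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}

\title{Polarity Reversal of KdV Solitary Waves over a Variable Bottom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the variable coefficient Korteweg--de Vries equation
$\dt u=-\dx(\dx^2u+3\alpha(\eps t)u^2)$, which describes long waves over a
slowly varying bottom, when $\alpha$ changes sign. At such a turning point the
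adiabatic description of a solitary wave breaks down and the wave is destroyed.
We prove that a solitary wave of the opposite sign emerges on the other side. As
$\eps\to0$ it carries a fraction $\Theta\in(0,1)$ of the incident momentum,
where $\Theta$ depends neither on the profile $\alpha$ nor on the incident wave.
If $\alpha$ is monotone, the number of reversed solitons tends to infinity.
\end{abstract}

\section{Introduction}

We follow a solitary wave of the variable coefficient Korteweg--de Vries (KdV)
equation
\begin{equation}\label{vKdV}
\dt u=-\dx\big(\dx^2u+3\alpha(\eps t)u^2\big),\qquad 0<\eps\ll1,
\end{equation}
through a zero of $\alpha$. This equation is the standard model for long surface
and internal waves over a slowly varying bottom \cite{Jo,GPT}. The variable $t$
measures distance along the channel, $x$ is a retarded time, and $\alpha$ is
determined by the local depth. Where $\alpha\ne0$, a rescaling turns
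\eqref{vKdV} into the equation $\dt u=-\dx(\dx^2u+3u^2-b(t,x)u)$ of Dejak and
Sigal \cite{DS}, with $b$ linear in $x$.

For constant $\alpha\neq0$ the solitary waves are
\begin{equation}\label{soliton}
u=\alpha^{-1}Q_\kappa(x-x_0-4\kappa^2t),\qquad
Q_\kappa(x):=2\kappa^2\sech^2(\kappa x).
\end{equation}
They have the sign of $\alpha$, and their momentum $\int u^2$ is
$16\kappa^3/3\alpha^2$. Momentum is conserved by \eqref{vKdV}, which suggests
the adiabatic law $\kappa\propto|\alpha|^{2/3}$. For internal waves, $\alpha$
vanishes at the \emph{turning point}, where the two layers of the fluid have
about the same depth. The adiabatic law predicts that the wave flattens out as it
approaches this point, and the law ceases to apply when
$|\alpha|\sim\eps^{1/3}$. Beyond the turning point only solitary waves of the
opposite sign exist, although $\int u$ keeps its original value.

Whether such waves are produced was debated in the 1970s \cite{KaNe,DR}.
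Numerical and formal studies by Knickerbocker and Newell \cite{KnNe}, by
Helfrich, Melville and Miles \cite{HMM}, and by Grimshaw, Pelinovsky and Talipova
\cite{GPT} indicate that they are. These studies point to the shelf left behind
the incident wave as a seed for the new ones. Reversal has also been observed in
the ocean \cite{SMN}.

The rigorous theory of KdV solitary waves over a variable bottom began with
\cite{DS}, where $b$ is small and slowly varying. Holmer \cite{Ho} allowed
$b=b_0(hx,ht)$ of order one and reached times of order $h^{-1}\log h^{-1}$.
Mu\~noz \cite{Mu} followed a soliton for all times through a positive monotone
coefficient. Westdorp and Hupkes \cite{WH} treated changes of amplitude of order
one caused by a multiplicative forcing. In all these results the solution stays
close to a single soliton whose parameter $\kappa$ remains in a compact subset of
$(0,\infty)$. We know of no rigorous result on the passage through a turning
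point. It is remarked in \cite{Mu} that even the production of a secondary
soliton by a slowly varying medium had no proof.

We prove that reversal occurs and that it obeys a universal law. If $A_-$ is the
incident amplitude and $A_+$ is the largest outgoing one, then
\begin{equation}\label{law}
\lim_{\eps\to0}\frac{A_+}{A_-}
=-\Theta^{2/3}\Big|\frac{\alpha(+\infty)}{\alpha(-\infty)}\Big|^{1/3}
\end{equation}
for an absolute constant $\Theta\in(0,1)$. We also determine when secondary
solitons appear in the absence of a turning point.

Near the turning point the solution is not close to any soliton, so it cannot be
followed by modulation theory. We follow instead the lowest eigenvalue of the Lax
operator. The shelf creates eigenvalues as soon as $\alpha$ has changed sign. The
main difficulty is to show that one of them is amplified at exactly the adiabatic
rate, in the presence of a large and uncontrolled remainder. Any loss in the rate
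would leave a soliton of vanishing size. We obtain the exact rate from a
commutator identity for the Lax flow. It involves the conserved density built
from the diagonal Green's function, as in Killip and Vi\c san \cite{KV}, and it
enters through a functional of interaction Morawetz type. Universality comes from
a uniqueness theorem for a limit equation. There we use the monotonicity method
of Kato \cite{Ka} and of Martel and Merle \cite{MM}, and the weighted estimates
of Pego and Weinstein \cite{PW} in the $L^2$ setting of Mizumachi and Tzvetkov
\cite{MT}.

The results are stated in the next section, together with a plan of the proof.
Functions are real valued, $\|\cdot\|$ is the $L^2(\R)$ norm, and $C,c$ denote
positive constants.

\section{Preliminaries, Hypotheses, and the Main Results}

We work with the equation
\begin{equation}\label{eq}
\dt u=-\dx\big(\dx^2u+3a(t)u^2\big),\qquad a\in C^\infty(\R).
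\end{equation}
It is globally wellposed in $L^2$, with uniqueness in a Bourgain space $X^{0,b}$,
$b>\frac12$, and $\|u\|$ is conserved. The proof for constant $a$ \cite{Bo,KPV}
applies, because multiplication by a compactly supported $C^1$ function of $t$ is
bounded on $X^{0,b}$ for $|b|\le1$. The resulting bounds depend only on $\|u\|$
and on local $C^1$ norms of $a$. Schwartz data give Schwartz solutions \cite{Ka}.
We compute with Schwartz solutions. The time-integrated conclusions involve only
quantities that are continuous on $L^2$, so they extend to $L^2$ solutions by
density.

Set $v:=au$ and $L:=-\dx^2-v$. Let $-\kappa_1^2<-\kappa_2^2<\cdots$ be the
negative eigenvalues of $L$, with normalized eigenfunctions $\psi_j$. We write
$\kappa:=\kappa_1$ and $\psi:=\psi_1>0$, and put $\kappa=0$ if there is no
eigenvalue. Where $a\ne0$, let $\gamma:=\dot a/a$. Then
\begin{equation}\label{Lax}
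\dt v=-\dx(\dx^2v+3v^2)+\gamma v,\qquad \dot L=[B,L]-\gamma v,
\end{equation}
where $B:=-4\dx^3-6v\dx-3v_x$ is anti-self-adjoint. Consequently
\begin{equation}\label{eig}
\frac{d}{dt}\kappa_j^2=\gamma\int v\psi_j^2
=\gamma\big(\kappa_j^2+\|\psi_j'\|^2\big).
\end{equation}
In particular, while $|a|$ is nondecreasing, every eigenvalue persists and
$\kappa_j^2/|a|$ is nondecreasing. The sharp inequality \cite{GGKM,LT}
\begin{equation}\label{LT}
\tfrac{16}{3}\sum\nolimits_j\kappa_j^3\le\|v\|^2
\end{equation}
shows that
\[
\theta:=\frac{16\kappa^3}{3\|v\|^2}
\]
lies in $[0,1]$. It is the fraction of the momentum carried by the largest
soliton.

We assume that $\alpha$ is smooth, and equal to nonzero constants $\alpha_-$ on
$(-\infty,-1]$ and $\alpha_+$ on $[1,\infty)$. For $t\ge1/\eps$ a Schwartz
solution of \eqref{vKdV} solves the KdV equation, so $L$ has a fixed finite
number $N_\eps$ of negative eigenvalues. By \cite{ES,GT} there are constants
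$x_j$ such that, for every $c>0$,
\[
\lim_{t\to\infty}\ \sup_{x\ge ct}\Big|u(t,x)-\alpha_+^{-1}\sum_{j=1}^{N_\eps}
Q_{\kappa_j}(x-x_j-4\kappa_j^2t)\Big|=0 .
\]
These are the \emph{outgoing solitons}. We write $\theta_\eps^+$ for the value of
$\theta$ on $t\ge1/\eps$. The incident wave is $S:=\alpha_-^{-1}Q_{\kappa_-}$,
with $\kappa_->0$ arbitrary.

\begin{thm}\label{main}
There is an absolute constant $\Theta\in(0,1)$ with the following property.
Suppose that $\alpha$ vanishes only at $0$ and that $\alpha'(0)\ne0$. Let $u^\eps$
be Schwartz solutions of \eqref{vKdV} with $\|u^\eps(-1/\eps)-S\|\to0$ as
$\eps\to0$. Then
\[
\lim_{\eps\to0}\theta^+_\eps=\Theta .
\]
Thus for small $\eps$ there is an outgoing soliton, its sign is opposite to that
of $S$, and \eqref{law} holds. If in addition $\alpha$ is monotone on $[0,1]$,
then $N_\eps\to\infty$.
\end{thm}

Replacing $(u,\alpha)$ by $(-u,-\alpha)$, we may assume $\alpha'(0)>0$. The
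constant $\Theta$ comes from a problem without parameters. Put
\begin{equation}\label{scale}
u^\eps(t,x)=\lambda^{1/2}\|u^\eps\|\,U^\eps(\lambda^3t,\lambda x),\quad
\lambda:=\big(\alpha'(0)\|u^\eps\|\eps\big)^{2/9},\quad
T_\eps:=\lambda^3/\eps .
\end{equation}
Then $T_\eps\to\infty$, $\|U^\eps\|=1$, and $U^\eps$ solves \eqref{eq} with
$a_\eps(t)=T_\eps\,\alpha(t/T_\eps)/\alpha'(0)$. This scaling does not change
$\theta$ or the number of eigenvalues. Since $a_\eps(t)\to t$ in $C^1_{\rm loc}$,
the limit equation is
\begin{equation}\label{inner}
\dt U=-\dx\big(\dx^2U+3tU^2\big).
\end{equation}
We call a solution of \eqref{inner} \emph{incoming} if $\|U\|=1$ and
$\theta(t)\to1$ as $t\to-\infty$.

\begin{thm}\label{innerthm}
Up to translation in $x$ there is exactly one incoming solution $U$. For each
$t>0$ its Lax operator has infinitely many negative eigenvalues, and $\theta(t)$
has a limit $\Theta\in(0,1)$ as $t\to+\infty$. In the setting of
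Theorem~\ref{main}, suitable translates of $U^\eps$ converge to $U$ in $L^2(\R)$
at every time $t\in\R$.
\end{thm}

The same tools settle the question of secondary solitons when there is no turning
point.

\begin{thm}\label{second}
Let $\alpha>0$ and $u^\eps(-1/\eps)=S$. If $\alpha$ is nonincreasing, then
$N_\eps=1$ for small $\eps$. Otherwise $N_\eps\to\infty$ as $\eps\to0$.
\end{thm}

We do not compute $\Theta$. We also do not determine how the remaining fraction
$1-\Theta$ is divided between the smaller solitons and the radiation.

\begin{proof}[Outline of the proof and plan of the paper]
In Section~\ref{S:adiabatic} we show that $\theta$ is nearly constant for large
$|t|$, provided it exceeds $|t|^{-4/7}$. Section~\ref{S:location} locates the
soliton when $\theta$ is close to $1$. In Section~\ref{S:shelf} we show that an
incoming solution has a shelf whose sign is opposite to that of the soliton. For
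$t>0$ the shelf is an attractive potential, and \eqref{eig} then gives
$\theta\ge ct^{-1/2}$. Since $\frac12<\frac47$, Section~\ref{S:adiabatic} applies
and $\theta$ has a positive limit. Uniqueness of the incoming solution is proved
in Section~\ref{S:unique}, and in Section~\ref{S:limit} we let $\eps\to0$. Two
linear lemmas are proved in the appendices.
\end{proof}

\section{Adiabatic Invariance of the Largest Soliton}\label{S:adiabatic}

By \eqref{eig},
\begin{equation}\label{F}
\frac{d}{dt}\log\theta=\gamma F(v),\qquad
F(v):=\frac{3}{2\kappa^2}\int v\psi^2-2 .
\end{equation}
The functional $F$ vanishes on solitons. In this section we show, in effect, that
its time average is small for any solution. We do so by computing the velocity of
the eigenfunction in two ways.

If $\dt\varphi=B\varphi$, then $\dt\varphi^2=-\dx j$, where
\begin{equation}\label{j}
j:=8\varphi\varphi''-4\varphi'^2+6v\varphi^2
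=4(\varphi^2)''-12\varphi'^2+6v\varphi^2 .
\end{equation}
We compare this conservation law with the one in the next lemma, which is proved
in Appendix~\ref{A:green}.

\begin{lemma}\label{green}
Let $v$ be a Schwartz function with $\|v\|^2\le6p$, where $p\ge1$. Suppose that
$H:=L+\mu^2\ge\Delta$, with $1\le\mu\le2$ and $0<\Delta\le\frac12$. Put
$\rho(x):=1/(2H^{-1}(x,x))$, and let $\rho^\flat$ be the derivative of $\rho$
with respect to the potential in the direction $v$.
\begin{enumerate}
\item We have $0<\rho\le Cp^{1/3}$, $\|\rho^\flat\|\le Cp^{5/6}/\Delta$ and
$\|\rho-\mu\|\le Cp^{5/6}|\log\Delta|$.
\item If $v$ solves \eqref{Lax}, then
$\dt\rho+\dx\big((4\mu^2+2v)\rho\big)=\gamma\rho^\flat$.
\item For every Schwartz function $\varphi$, the quantity
$\mathcal M:=\int\rho\,\big(j-(4\mu^2+2v)\varphi^2\big)$ satisfies
\[
-12\|\rho\|_\infty\ip{\varphi}{H\varphi}\le\mathcal M\le0 .
\]
\end{enumerate}
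\end{lemma}

\begin{prop}\label{step}
There are absolute constants $\nu_0$ and $C$ with the following property. Suppose
that $a\ne0$, $|\gamma|\le\Gamma$ and $|\dot\gamma|\le\Gamma^2$ on $[t,t+\tau]$.
Put $\nu:=\Gamma/\kappa(t)^3$. If $\nu\le\nu_0$, $\theta(t)\ge\nu^{1/4}$ and
$\Gamma\tau\le\nu^{1/3}$, then
\[
\log\theta(t+\tau)\ge\log\theta(t)-C\nu^{\frac13+\frac1{25}} .
\]
\end{prop}

\begin{proof}
By the KdV scaling we may take $t=0$ and $\kappa(0)=1$. Then $\Gamma=\nu$ and
$\tau\le\nu^{-2/3}$. Put
\[
p:=\nu^{-1/4},\qquad\Delta:=\nu^{1/8},\qquad\ell:=\nu^{-5/6},\qquad
\mu^2:=1+2\Delta .
\]
Since $\|v\|=|a|\,\|u\|$, we have $\|v\|^2\le6p$ on $[0,\tau]$. Let
$\dt\varphi=B\varphi$ with $\varphi(0)=\psi(0)$, and put
$E:=-\ip{\varphi}{L\varphi}$. Then $\|\varphi\|=1$, $E(0)=1$, $E\le\kappa^2$, and
\begin{equation}\label{E}
\dot E=\gamma\int v\varphi^2,\qquad \int j=12E-6\int v\varphi^2 .
\end{equation}
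For any $\phi\in H^1$,
\begin{equation}\label{GN}
\int|v|\phi^2\le\|v\|\,\|\phi\|^{3/2}\|\phi'\|^{1/2}
\le\tfrac12\|\phi'\|^2+C\|v\|^{4/3}\|\phi\|^2 .
\end{equation}
Hence $\|\phi'\|^2+\int|v|\phi^2\le Cp^{2/3}$ whenever $\|\phi\|=1$ and
$\ip{\phi}{L\phi}\le0$. By \eqref{eig}, \eqref{E} and continuity,
\[
|E-1|+|\kappa^2-1|\le C\nu\tau p^{2/3}\le C\nu^{1/6}\ll\Delta
\quad\text{on }[0,\tau].
\]
So $H\ge\Delta$, $\ip{\varphi}{H\varphi}\le3\Delta$, and Lemma~\ref{green}
applies.

Put $\sigma:=\rho-\mu$ and $J:=(4\mu^2+2v)\rho-4\mu^3$. Then
$\dt\sigma+\dx J=\gamma\rho^\flat$ and $\|\sigma\|+\|J\|\le Cp^{5/6}|\log\nu|$.
Fix a smooth $\chi\ge0$, supported in $[-1,1]$, with $\int\chi=1$. Put
$\chi_\ell:=\ell^{-1}\chi(\cdot/\ell)$ and
$K(x):=1_{x>0}-\int_{-\infty}^x\chi_\ell$. Then $\|K\|\le C\ell^{1/2}$ and
$K'=\delta_0-\chi_\ell$. Consider
\[
I:=\int\varphi^2\,(K*\sigma).
\]
The two conservation laws give
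\[
\dot I=\int(j\sigma-\varphi^2J)+R
=\mathcal M-\mu\Big(\int j-4\mu^2\Big)+R,
\]
where
\[
R:=-\int j\,(\chi_\ell*\sigma)+\int\varphi^2\,(\chi_\ell*J)
+\gamma\int\varphi^2\,(K*\rho^\flat).
\]
In the first term of $R$ we use the second form of $j$ in \eqref{j} and move two
derivatives onto $\chi_\ell$. This bounds the term by
$Cp^{2/3}\ell^{-1/2}\|\sigma\|$. Therefore
\begin{align*}
|R|&\le C\ell^{-1/2}p^{3/2}|\log\nu|+C\nu\ell^{1/2}p^{5/6}\Delta^{-1}
=C\nu^{1/24}|\log\nu|+C\nu^{1/4},\\
|\mathcal M|&\le Cp^{1/3}\Delta=C\nu^{1/24},\\
|I|&\le C\ell^{1/2}p^{5/6}|\log\nu|=C\nu^{-2/3+1/24}|\log\nu| .
\end{align*}
By \eqref{E}, $\int j-4\mu^2=8-6\int v\varphi^2+O(\Delta)$. Integrating the
formula for $\dot I$, we obtain
\[
\Big|\int_0^\tau\Big(\int v\varphi^2-\frac43\Big)dt\Big|\le C\nu^{-2/3+1/25}.
\]
Since $|\gamma(t)-\gamma(0)|\le\nu^2\tau$ and $\nu^2\tau^2p^{2/3}\le\nu^{1/2}$, it
follows from \eqref{E} that
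\[
E(\tau)-1=\tfrac43\log|a(\tau)/a(0)|+O\big(\nu^{1/3+1/25}\big).
\]
The right side is $O(\nu^{1/3})$, so the same formula holds for $\log E(\tau)$.
The claim follows, because $\kappa(\tau)^2\ge E(\tau)$ and $\theta$ is a constant
multiple of $\kappa^3/a^2$.
\end{proof}

There is an $A\ge1$, depending only on $\alpha$, such that the coefficients
$a_\eps$ satisfy
\begin{equation}\label{A}
|a|\ge|t|/A,\qquad|\gamma|\le A/|t|,\qquad|\dot\gamma|\le A^2/t^2
\end{equation}
for $0<|t|\le T_\eps$. For $a(t)=t$ we can take $A=1$.

\begin{cor}\label{adiabatic}
Let $\|u\|=1$. Let $t_0$ and $t_1$ have the same sign, in either order, and assume
\eqref{A} between them. If $T:=\min(|t_0|,|t_1|)$ is large enough in terms of $A$
and $\theta(t_0)>T^{-4/7}$, then
\[
\theta(t_1)\ge\big(1-C_AT^{-2/25}\big)\,\theta(t_0).
\]
\end{cor}

\begin{proof}
The symmetry $(t,x)\mapsto(-t,-x)$ reduces us to $t_0<t_1$. Suppose that
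$\theta(t)\ge\frac12T^{-4/7}$ at some $t\in[t_0,t_1]$, and take $\Gamma=2A/|t|$.
Since $\kappa^3=\frac3{16}a^2\theta$, we have $\nu\le C_A|t|^{-3}T^{4/7}$. For
large $T$ this gives $\nu\le|t|^{-2}$ and
$\nu^{1/4}\le C_AT^{-17/28}\le\theta(t)$. Proposition~\ref{step} then applies with
$\tau=\nu^{1/3}/\Gamma\le|t|/2$. In this step $\log\theta$ decreases by at most
$C\nu^{1/25}\Gamma\tau\le C_A|t|^{-1-2/25}\tau$.

We iterate from $t_0$. The steps are bounded below in length, and a last
incomplete step costs at most $CT^{-2/3}$. The total loss is at most
$C_AT^{-2/25}$, so the assumption $\theta\ge\frac12T^{-4/7}$ is maintained
throughout.
\end{proof}

\section{Location of a Dominant Soliton}\label{S:location}

When $\theta$ is close to $1$, we define the position of the soliton by
$X:=\int x\psi^2$.

\begin{lemma}\label{location}
If $\theta\ge\frac34$, then $\kappa^2\|(x-X)\psi\|^2\le2$ and
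\[
|\dot X-4\kappa^2|\le C(1-\theta)^{1/2}\kappa^2+C|\gamma|/\kappa .
\]
Moreover, $\kappa^{-2}v(X+\cdot/\kappa)\to Q_1$ in $L^2$ as $\theta\to1$,
uniformly in $v$.
\end{lemma}

\begin{proof}
We scale and translate so that $\kappa=1$ and $X=0$. By \eqref{LT},
$L+1\ge\frac12$ on $\psi^\perp$. Let $\mathcal R$ be the inverse of $L+1$ on
$\psi^\perp$, extended by $\mathcal R\psi=0$. Since $x\psi\perp\psi$ and
$\ip{x\psi}{(L+1)x\psi}=1$, we have $\|x\psi\|^2\le2$.

Put $w:=\psi'/\psi$, so that $v=1-w'-w^2$, and put $\tilde v:=1+w'-w^2$. Using
$w(\pm\infty)=\mp1$ and an integration by parts, we find
\[
\|\tilde v\|^2=\|v\|^2-\tfrac{16}3\le C(1-\theta),\qquad
\int\tilde v\psi^2=1-3\|\psi'\|^2 .
\]
Differentiating $(L+\kappa^2)\psi=0$ in time gives
$\dt\psi=B\psi+\gamma\mathcal R(v\psi)$. Hence
\begin{align*}
\dot X&=6\int v\psi^2-12\|\psi'\|^2+2\gamma\ip{x\psi}{\mathcal R(v\psi)}\\
&=4+2\int\tilde v\psi^2+2\gamma\ip{x\psi}{\mathcal R(v\psi)} .
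\end{align*}
By \eqref{GN}, $\psi$ is bounded in $H^2$. This proves the bound on $\dot X$.

Now take a sequence of potentials with $\theta\to1$. Along a subsequence, $v$
converges weakly and $\psi$ converges in $L^2$ and in $C^1_{\rm loc}$. The limit
of $\psi$ is a nonzero nonnegative solution of a Schr\"odinger equation, so it is
positive. Since $\tilde v\to0$, its logarithmic derivative solves $w'=w^2-1$. As
the limit lies in $L^2$ and has $\int x\psi^2=0$, this forces $w=-\tanh x$. Thus
$v\to Q_1$ in $L^2_{\rm loc}$. Finally $\|v\|^2\to\frac{16}3=\|Q_1\|^2$, so the
convergence holds in $L^2$.
\end{proof}

\section{The Shelf and the Reversed Soliton}\label{S:shelf}

In this section $U$ is an incoming solution and $k(t):=(3t^2/16)^{1/3}$, so that
$\kappa=k\theta^{1/3}$. Letting $t_0\to-\infty$ in Corollary~\ref{adiabatic} and
using Lemma~\ref{location}, we obtain, as $t\to-\infty$,
\begin{equation}\label{in}
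1-\theta\le C|t|^{-2/25},\qquad\dot X=(4+o(1))k^2,\qquad
X=-(c_*+o(1))|t|^{7/3},
\end{equation}
where $c_*:=\frac{12}{7}(\frac3{16})^{2/3}$. We first show that the region ahead
of the soliton is empty.

\begin{lemma}\label{ahead}
For all sufficiently negative $t_1$ and all $R\ge0$,
\[
\int_{x\ge X(t_1)+R}U(t_1,x)^2\,dx\le Ce^{-k(t_1)R/4}.
\]
\end{lemma}

\begin{proof}
Put $b:=k(t_1)/8$ and, for $t\le t_1$,
\[
\xi(t):=X(t_1)+R-\int_t^{t_1}\kappa^2,\qquad
\phi:=\tfrac12\big(1+\tanh b(x-\xi(t))\big),\qquad Z:=\int\phi U^2 .
\]
Since $\dot X\ge3\kappa^2$, we have $\xi-X\ge R+2\int_t^{t_1}\kappa^2$. By
Lemma~\ref{location}, $Z(t)\to0$ as $t\to-\infty$.

Let $h:=\phi_x^{1/2}U$. We have $|\phi_{xx}|\le2b\phi_x$,
$\phi_{xxx}\le4b^2\phi_x$ and $7b^2\le\kappa^2/4$. Therefore
\[
\dot Z=\int\phi_x\big(-3U_x^2+4vU^2-\kappa^2U^2\big)+\phi_{xxx}U^2
\le-\tfrac32\|h'\|^2-\tfrac34\kappa^2\|h\|^2+4\int vh^2 .
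\]
Write $v=Q_\kappa(\cdot-X)+r$, where $\|r\|^2=o(\kappa^3)$. By \eqref{GN},
$4\int rh^2\le\|h'\|^2+\frac14\kappa^2\|h\|^2$. Also $4Q_\kappa\le\frac14\kappa^2$
outside $|x|\le3/\kappa$. Hence
\[
\dot Z\le8\kappa^2\int_{|x-X|\le3/\kappa}h^2\le Cb\kappa^2e^{-2b(\xi-X)} .
\]
Integrating from $-\infty$ to $t_1$ gives $Z(t_1)\le Ce^{-2bR}$, which is the
claim.
\end{proof}

The next lemma describes the shelf. It says that, in an averaged sense, $U$
behaves like a positive multiple of $|x|^{-8/7}$ as $x\to-\infty$. The incoming
soliton, in contrast, is negative.

\begin{lemma}\label{shelf}
For every $t_1\in\R$ and $\Phi\in C_c^\infty((-\infty,0))$,
\[
\lim_{T\to\infty}T^{1/3}\int\Phi\big(x/T^{7/3}\big)U(t_1,x)\,dx
=\frac{3}{7c_*}\int_{-\infty}^0|s|^{-4/3}\,\Phi\big(-c_*|s|^{7/3}\big)\,ds .
\]
\end{lemma}

\begin{proof}
Put $\Phi_T:=\Phi(\cdot/T^{7/3})$ and $y(s):=-c_*|s|^{7/3}$. Choose $\Lambda>0$
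so that $y(-\Lambda)$ lies strictly to the left of the support of $\Phi$. We
integrate the identity
\begin{equation}\label{mass}
\frac{d}{dt}\int\Phi_TU=3a(t)\int\Phi_T'U^2+\int\Phi_T'''U,
\end{equation}
with $a(t)=t$, from $-\Lambda T$ to $t_1$. By \eqref{in} and Lemma~\ref{ahead},
$\int\Phi_TU(-\Lambda T)$ is exponentially small in $T$. The last term of
\eqref{mass} contributes $O(T^{1-35/6})$. Substituting $t=Ts$ in the remaining
term, we get
\[
T^{1/3}\int\Phi_TU(t_1)
=\int_{-\Lambda}^{t_1/T}3s\int\Phi'\big(x/T^{7/3}\big)U(Ts,x)^2\,dx\,ds+o(1).
\]
The inner integral is bounded. For $s<0$ it tends to $\Phi'(y(s))$, by
Lemma~\ref{location} and \eqref{in}. So the limit is
\[
\int_{-\infty}^03s\,\Phi'(y(s))\,ds
=-\frac9{7c_*}\int_{-\infty}^0|s|^{-1/3}\frac{d}{ds}\Phi(y(s))\,ds,
\]
and an integration by parts completes the proof.
\end{proof}

\begin{prop}\label{Theta}
For each $t>0$ the operator $L(t)$ has infinitely many negative eigenvalues. The
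limit $\Theta:=\lim_{t\to+\infty}\theta(t)$ exists and lies in $(0,1)$.
\end{prop}

\begin{proof}
Take a nonzero $\chi\in C_c^\infty((-2,-1))$ and put
$\chi_T:=\chi(\cdot/T^{7/3})$. By Lemma~\ref{shelf} with $\Phi=\chi^2$,
\[
\ip{\chi_T}{L(t)\chi_T}\le CT^{-7/3}-ctT^{-1/3}<0
\]
for $t>0$ and $T$ large. The functions $\chi_{2^n}$ have disjoint supports, so the
min-max principle gives infinitely many eigenvalues.

By \eqref{eig}, $\kappa(t)^2\ge\kappa(1)^2t$ for $t\ge1$. Hence
$\theta(t)\ge ct^{-1/2}>t^{-4/7}$ for large $t$. Corollary~\ref{adiabatic} now
gives
\[
\liminf_{t\to\infty}\theta(t)\ge\big(1-CT^{-2/25}\big)\theta(T)>0
\]
for all large $T$. So the limit exists and is positive.

Suppose that $\Theta=1$. Then $-U(-t,-x)$ is also an incoming solution. Applying
Lemma~\ref{ahead} to it, we see that for large $t_1$ the function $U(t_1)$ decays
exponentially, in the $L^2$ sense, as $x\to-\infty$. This contradicts
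Lemma~\ref{shelf}.
\end{proof}

\section{Uniqueness of the Incoming Solution}\label{S:unique}

Let $U_1$ and $U_2$ be incoming solutions. We compare their profiles and their
sizes through
\[
d(t):=v_1(t,\cdot+X_1(t))-v_2(t,\cdot+X_2(t)),\qquad
\delta(t):=|\log(\theta_1(t)/\theta_2(t))| .
\]
For large $T$ we study the interval $[-4T,-T]$, after the KdV scaling that makes
$k(-T)=1$. We keep the original labels for its endpoints. In the new units
$1\le k\le3$ and $|\gamma|\le CT^{-3}$, and the intervals $[-4T,-2T]$ and
$[-2T,-T]$ have length comparable to $T^3$. We write $o(1)$ for quantities that
tend to zero as $T\to\infty$. By Lemmas~\ref{location} and~\ref{ahead},
\begin{equation}\label{close}
v_i(\cdot+X_i)=Q_k+o(1)\ \text{ in }L^2\big((1+e^{x/5})dx\big),\qquad
\dot X_i=4k^2+o(1).
\end{equation}
Define
\[
\|f\|_*:=\|e^{x/10}f\|_{H^{-1}},\qquad
\T_k:=\operatorname{span}\{\dx Q_k,\partial_kQ_k\},\qquad
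D(t):=\dist(d(t),\T_{k(t)}).
\]
All distances are measured in the norm $\|\cdot\|_*$. The following facts are
proved in Appendix~\ref{A:linear}.

\begin{lemma}\label{linear}
Let $\A:=-\dx(\dx^2-4k^2+6Q_k)$. The following statements hold uniformly for
$1\le k\le3$.
\begin{enumerate}
\item $\dist(e^{s\A}f,\T_k)\le Ce^{-cs}\dist(f,\T_k)$ for $s\ge0$.
\item Let $\partial_sz=\A z-3\dx(rz)+\gamma z$ on $[0,\tau]$, where $e^{x/10}z$ is
bounded in $L^2$ and $\|r\|+|\gamma|\le\eta\le1$. Then
\[
\|z(s)\|_*\le C_\tau\|z(0)\|_*,\qquad
\|z(s)-e^{s\A}z(0)\|_*\le C_\tau\eta\|z(0)\|_* .
\]
\item The functionals $\kappa$, $X$ and $F$ are differentiable on an $L^2$
neighbourhood of $Q_k$. Their differentials are continuous maps from this
neighbourhood into the dual of the space with norm $\|\cdot\|_*$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{window}
There is an absolute constant $\tau_0$ such that, for $T$ large,
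$\tau_0\le\tau\le2\tau_0$ and $0\le s\le\tau$, the following estimates hold in
the interval under consideration:
\begin{align}
\|d(t)\|_*&\le C\big(D(t)+\delta(t)\big),\label{w1}\\
\delta(t+s)&\le\delta(t)+CT^{-3}\big(D(t)+o(1)\delta(t)\big),\label{w2}\\
D(t+\tau)&\le\tfrac12D(t)+o(1)\delta(t).\label{w3}
\end{align}
\end{lemma}

\begin{proof}
Let $k=k(t)$. The two centred profiles both have $X=0$, and their values of
$\kappa$ differ by at most $C\delta$. By \eqref{close} and
Lemma~\ref{linear}(3), the differential of $(X,\kappa)$ at $Q_k$ maps $d$ to a
vector of size at most $C\delta+o(1)\|d\|_*$. This differential is injective on
$\T_k$, which gives \eqref{w1}.

Put $\hat v_i(s):=v_i(t+s,\cdot+X_i(t)+4k^2s)$ and $z:=\hat v_1-\hat v_2$. Then
$z(0)=d(t)$, and $z$ solves the equation of Lemma~\ref{linear}(2) with
$r=\hat v_1+\hat v_2-2Q_k$ and $\eta=o(1)$. Write $D=D(t)$ and
$\delta=\delta(t)$. We obtain
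\begin{equation}\label{z}
\|z(s)\|_*\le C_\tau(D+\delta),\qquad
\dist(z(s),\T_k)\le Ce^{-cs}D+o(1)(D+\delta).
\end{equation}
Fix $\tau_0$ so that $Ce^{-c\tau_0}\le\frac14$.

The functional $F$ is translation invariant and vanishes on all solitons. So its
differential at $Q_k$ vanishes on $\T_k$, and
\[
|F(v_1)-F(v_2)|=|F(\hat v_1)-F(\hat v_2)|\le C\dist(z,\T_k)+o(1)\|z\|_* .
\]
Together with \eqref{F} and \eqref{z}, this proves \eqref{w2}.

It remains to recentre at time $t+\tau$. Put $h_i:=X(\hat v_i(\tau))$. Then
$h_i=o(1)$ and $|h_1-h_2|\le C\|z(\tau)\|_*$. By \eqref{close},
$\|\dx\hat v_2-\dx Q_k\|_*=o(1)$. Therefore
\begin{align*}
d(t+\tau)&=z(\tau,\cdot+h_1)+\hat v_2(\tau,\cdot+h_1)-\hat v_2(\tau,\cdot+h_2)\\
&=z(\tau,\cdot+h_1)+(h_1-h_2)\dx Q_k+o(1)|h_1-h_2| ,
\end{align*}
where the error is measured in $\|\cdot\|_*$. Translation by $h_1$ multiplies this
norm by $1+o(1)$. That translation, and the change from $k(t)$ to $k(t+\tau)$,
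move the unit sphere of $\T_k$ by $o(1)$. So \eqref{w3} follows from \eqref{z}.
\end{proof}

\begin{prop}\label{unique}
$U_2$ is a translate of $U_1$.
\end{prop}

\begin{proof}
Let $\delta_j:=\sup_{t\le-2^j}\delta(t)$, and let $D_j$ be the value of $D(-2^j)$
in the units belonging to $T=2^j$. The sequence
$m_j:=\sup_{i\ge j}(D_i+\delta_i)$ is bounded, and $\delta_j\le C2^{-2j/25}$ by
\eqref{in}.

Take $T=2^j$ and put $\vartheta:=4^{-2/3}$. In the units belonging to $T$, the
weight belonging to $4T$ is $e^{x/(10\vartheta)}$. We interpolate between
\eqref{w1} for that weight and the unweighted bound $\|d\|\le C$. This gives
$D(-4T)\le Cm_{j+2}^\vartheta$.

Divide each of $[-4T,-2T]$ and $[-2T,-T]$ into intervals with lengths in
$[\tau_0,2\tau_0]$. Their number is comparable to $T^3$. On $[-4T,-2T]$,
\eqref{w3} gives
\[
D(-2T)\le r_j+o(1)\delta_{j+1},\qquad r_j:=Ce^{-c8^j}m_{j+2}^\vartheta .
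\]
On $[-2T,-T]$, \eqref{w2} and \eqref{w3} show that $\delta+2CT^{-3}D$ grows by a
factor of at most $1+o(1)T^{-3}$ in each step. Hence, for large $j$,
\[
\delta_j\le2^{1/25}\delta_{j+1}+Cr_j,\qquad D_j\le Cr_j+\delta_j .
\]
We iterate the first inequality. Since $2^{n/25}\delta_{j+n}\to0$, we get
$\delta_j\le C\sum_{n\ge0}2^{n/25}r_{j+n}\le Cr_j$. Thus, with a smaller $c$,
\[
m_j\le e^{-c8^j}m_{j+2}^\vartheta
\]
for all large $j$. Because $64\vartheta>1$ and $m_j$ is bounded, iterating this
inequality gives $m_j=0$. By \eqref{w1}, $d(-2^j)=0$, and uniqueness for the
Cauchy problem completes the proof.
\end{proof}

\section{Passage to the Limit and Proof of the Main Theorems}\label{S:limit}

\begin{proof}[Proof of Theorem~\ref{innerthm}]
By Propositions~\ref{Theta} and~\ref{unique}, it remains to prove existence and
convergence. Let $U^\eps$ be given by \eqref{scale}; a superscript $\eps$ marks
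the associated quantities. By assumption $\theta^\eps(-T_\eps)\to1$. So
Corollary~\ref{adiabatic} gives a $T_0$ such that
\begin{equation}\label{low}
\theta^\eps(t)\ge1-C_A|t|^{-2/25}-o(1)\ge\tfrac34\qquad(-T_\eps\le t\le-T_0),
\end{equation}
where now $o(1)\to0$ as $\eps\to0$. Translate $U^\eps$ so that $X^\eps(-T_0)=0$.

On compact time intervals, $U^\eps$ is bounded in $X^{0,b}$, and hence in
$L^2_tH^1_{\rm loc}$ by local smoothing. So every sequence $\eps\to0$ has a
subsequence along which $U^\eps$ converges to some $U$, strongly in
$L^2_{\rm loc}(\R^2)$ and weakly in $L^2(\R)$ at each time. The limit lies locally
in $X^{0,b}$ and solves \eqref{inner}. In particular $\|U\|$ is constant and at
most $1$.

Fix $t\le-T_0$. By Lemma~\ref{location}, $X^\eps(t)$ is bounded and the
eigenfunctions $\psi^\eps(t)$ are precompact in $L^2\cap L^4$. Using their limits
as test functions, we see that the eigenvalue parameter of $U$ satisfies
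$\kappa(t)\ge\limsup\kappa^\eps(t)$. By \eqref{LT} and \eqref{low},
\[
1\ge\|U\|^2\ge\frac{16\kappa(t)^3}{3t^2}\ge1-C_A|t|^{-2/25}.
\]
Letting $t\to-\infty$ shows that $\|U\|=1$ and that $U$ is incoming. Since the
norms converge, $U^\eps(t)\to U(t)$ strongly in $L^2$ for every $t$. The limit has
$X(-T_0)=0$, so by Proposition~\ref{unique} it does not depend on the
subsequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\theta$ refer to $U$, and let $T$ be large. By Theorem~\ref{innerthm},
$\theta^\eps(T)\to\theta(T)$, and $\theta(T)$ is close to $\Theta$. We apply
Corollary~\ref{adiabatic} from $T$ to $T_\eps$, and then from $T_\eps$ back to
$T$. Since $\theta^\eps(T_\eps)=\theta_\eps^+$, this gives
\[
\limsup_{\eps\to0}|\theta^+_\eps-\theta(T)|\le C_AT^{-2/25}.
\]
Letting $T\to\infty$ proves that $\theta_\eps^+\to\Theta$. The amplitude of
\eqref{soliton} is a constant multiple of
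$\operatorname{sgn}(\alpha)\,|\alpha|^{1/3}\|u\|^{4/3}$, so \eqref{law} follows.

The Lax operator of $U(1)$ has infinitely many negative eigenvalues. Hence for
every $n$ the Lax operator of $U^\eps(1)$ has at least $n$, once $\eps$ is small.
If $\alpha$ is monotone on $[0,1]$, these eigenvalues persist up to $T_\eps$, by
\eqref{eig}. So $N_\eps\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{second}]
Iterating Proposition~\ref{step} with $\Gamma=C\eps$ gives
$\theta\ge1-C\eps^{1/25}$ for $|t|\le1/\eps$. In particular $N_\eps\ge1$. If
$\alpha$ is nonincreasing, then by \eqref{eig} every eigenvalue persists backward
in time. Since $S$ has only one, $N_\eps=1$.

In general, put $P:=\|S\|^2$ and $y(s):=4\int_{-1}^s(3P\alpha^2/16)^{2/3}$. By
Lemma~\ref{location}, $\eps X(s/\eps)\to y(s)$. Let
$\Phi\in C_c^\infty((0,y(1)))$, and use \eqref{mass} with the test function
$\Phi(\eps x)$. As in the proof of Lemma~\ref{shelf},
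\[
\int\Phi(\eps x)\,u^\eps(1/\eps,x)\,dx\to\int_{-1}^13P\alpha\,\Phi'(y)\,ds
=-c\int_{-1}^1(\alpha^{-1/3})'\,\Phi(y)\,ds
\]
with $c>0$. Suppose that $\alpha'>0$ on an open interval $I$. Take $n$ nonzero
functions $\chi_i\in C_c^\infty(y(I))$ with disjoint supports, and let
$\Phi=\chi_i^2$. At time $1/\eps$, the quadratic form of $L$ at $\chi_i(\eps x)$
is then at most $C_n\eps-c_n$. Hence $N_\eps\ge n$ for small $\eps$.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{green}}\label{A:green}

Let $f_\pm>0$ solve $Hf_\pm=0$ and decay at $\pm\infty$, with
$f_-'f_+-f_-f_+'=1$. The kernel of $H^{-1}$ is $G(x,y)=f_-(x)f_+(y)$ for
$x\le y$. Put $g:=f_+f_-$ and $w_\pm:=f_\pm'/f_\pm$, so that
$\rho=\frac1{2g}=\frac12(w_--w_+)$.

\emph{Statement 1.} We use the formula
$1/g(x)=\min\{\ip{\phi}{H\phi}:\phi(x)=1\}$. A tent function of width $p^{-1/3}$
gives $\rho\le Cp^{1/3}$. By \eqref{GN},
\[
\phi(x)^2\le\|\phi\|\,\|\phi'\|\le Cp^{1/3}\Delta^{-1}\ip{\phi}{H\phi},
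\]
so $g\le Cp^{1/3}/\Delta$.

The derivative of $\rho$ with respect to the potential is the integral operator
with kernel $-G(x,y)^2/2g(x)^2$. Since $(f_\mp/f_\pm)'=\pm f_\pm^{-2}$ and
$H^{-2}\le H^{-1}/\Delta$, we have
\[
\int\frac{G(x,y)^2}{2g(x)^2}\,dx=g(y),\qquad
\int\frac{G(x,y)^2}{2g(x)^2}\,dy\le\frac{\rho(x)}{\Delta}.
\]
(The first identity is used in \cite{KV}.) By Schur's test the operator has norm
at most $Cp^{1/3}/\Delta$ on $L^2$. This gives the bound on $\rho^\flat$.

For the potential $\lambda v$, $0\le\lambda\le1$, the same argument applies with
$\Delta$ replaced by $\lambda\Delta+1-\lambda$. At $\lambda=0$ we have $\rho=\mu$.
Integration in $\lambda$ gives the bound on $\rho-\mu$.

\emph{Statement 2.} If $Hf=0$, then $Bf=v_xf-(4\mu^2+2v)f'$. Under the KdV flow,
$\dt f_\pm-Bf_\pm$ solves $Hf=0$ and decays at $\pm\infty$, so it is a multiple of
$f_\pm$. Therefore
\[
\dt w_\pm=\dx\big(v_x-(4\mu^2+2v)w_\pm\big).
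\]
Subtracting the two equations gives the conservation law for $\rho$. The term
$\gamma v$ in \eqref{Lax} adds $\gamma\rho^\flat$, by the chain rule.

\emph{Statement 3.} Put $m:=\frac12(w_++w_-)$. The Riccati equations
$w_\pm'+w_\pm^2=\mu^2-v$ give
\[
\rho'=-2m\rho,\qquad\mu^2-v=m'+m^2+\rho^2 .
\]
Hence
\[
\ip{\varphi}{H\varphi}=\int(\varphi'-m\varphi)^2+\rho^2\varphi^2,
\]
and
\[
\mathcal M=\int\rho\,\big(8\varphi\varphi''-4\varphi'^2
-4(m'+m^2+\rho^2)\varphi^2\big).
\]
Two integrations by parts give
\begin{align*}
8\int\rho\varphi\varphi''&=\int\rho\,(16m\varphi\varphi'-8\varphi'^2),\\
-4\int\rho m'\varphi^2&=\int\rho\,(8m\varphi\varphi'-8m^2\varphi^2).
\end{align*}
Therefore
\[
\mathcal M=-\int\rho\,\big(12(\varphi'-m\varphi)^2+4\rho^2\varphi^2\big),
\]
and the statement follows. \qed

\section{Proof of Lemma~\ref{linear}}\label{A:linear}

\emph{Statement 2.} Put $b:=\frac1{10}$ and $\zeta:=e^{bx}z$. Then
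\[
\partial_s\zeta=\A_0\zeta-(\dx-b)\big((6Q_k+3r)\zeta\big)+\gamma\zeta,\qquad
\A_0:=-(\dx-b)^3+4k^2(\dx-b).
\]
The symbol of $\A_0$ has real part at most $-3b\xi^2$. So for $0<s\le\tau$ the
operator $e^{s\A_0}$ is bounded on $H^{-1}$, and it maps $H^{-1}$ to $L^2$ with
norm at most $C_\tau s^{-1/2}$. The operator $e^{s\A_0}(\dx-b)$ maps $L^1$ to
$L^2$ with norm at most $C_\tau s^{-3/4}$, and $L^1$ to $H^{-1}$ with norm at most
$C_\tau s^{-1/4}$.

We have $\|(6Q_k+3r)\zeta\|_{L^1}\le C\|\zeta\|$. Duhamel's formula and the
singular Gronwall inequality then give
\begin{equation}\label{smooth}
\|\zeta(s)\|_{H^{-1}}+s^{1/2}\|\zeta(s)\|\le C_\tau\|\zeta(0)\|_{H^{-1}} .
\end{equation}
The difference $\zeta-e^{bx}e^{s\A}z(0)$ has zero initial value. It solves the
equation with $r=\gamma=0$ and with the source $-3(\dx-b)(r\zeta)+\gamma\zeta$.
The same argument bounds it in $H^{-1}$ by $C_\tau\eta\|\zeta(0)\|_{H^{-1}}$.

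\emph{Statement 1.} We use the theorem of Pego and Weinstein \cite{PW}; see also
\cite[Section~2]{MT}. It states that for $0<b<k$ the generalized kernel of $\A$
in $L^2(e^{2bx}dx)$ is $\T_k$, and that $e^{s\A}(1-\Pi)$ decays exponentially in
operator norm. Here $\Pi$ is the spectral projection onto $\T_k$, which does not
depend on $b$. Scaling to $k=1$ and interpolating between $b=\frac1{30}$ and
$b=\frac1{10}$ makes the constants uniform for $1\le k\le3$. Together with
\eqref{smooth} for $r=\gamma=0$ and $s\le1$, this gives
$\dist(e^{s\A}f,\T_k)\le Ce^{-cs}\|f\|_*$. Since $\T_k$ is invariant under
$e^{s\A}$, we may replace $\|f\|_*$ by $\dist(f,\T_k)$.

\emph{Statement 3.} Let $\mathcal R$ be the reduced resolvent of $L$ at
$-\kappa^2$. The $L^2$ gradients of $\kappa^2$, $X$ and $\int v\psi^2$ are
\[
\psi^2,\qquad2\psi\,\mathcal R(x\psi),\qquad\psi^2+2\psi\,\mathcal R(v\psi).
\]
For $v$ near $Q_k$ in $L^2$, the number $-\kappa^2$ is an isolated simple
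eigenvalue of $L$ and of $e^{\pm x/2}Le^{\mp x/2}$. By analytic perturbation
theory, $\cosh(x/2)\psi\in H^2$ and $\mathcal R:L^2\to H^2$ depend continuously on
$v$. So each gradient, multiplied by $e^{-x/10}$, is a continuous function of $v$
with values in $H^1$. This is the claim. \qed

\end{document}
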